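\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{rema}{Remark}

\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\title{On integral Hodge classes on threefolds of Kodaira dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $X$ be a smooth complex projective threefold. We identify $H^4(X,\Z)$ with $H_2(X,\Z)$, and we write $Z(X)$ for the group of integral Hodge classes of degree $4$ modulo classes of $1$-cycles. This group is finite, by the hard Lefschetz theorem and the theorem on $(1,1)$-classes. It is a birational invariant \cite{SV}, and it vanishes exactly when $X$ satisfies the integral Hodge conjecture. Koll\'ar \cite{trento} found hypersurfaces for which it does not vanish. In the other direction, one has the following.

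\begin{theo}[Voisin \cite{Vo}, Totaro \cite{To}]\label{known}
If $X$ is uniruled, or if $\kappa(X)=0$ and $H^0(X,K_X)\neq0$, then $Z(X)=0$.
\end{theo}

Voisin treated uniruled threefolds and those with $K_X\cong\OO_X$ and $H^2(X,\OO_X)=0$. Abelian threefolds are due to Grabowski \cite{Gr}, and the remaining cases to Totaro. The uniruled case has recently been generalized to rationally connected fibrations of any dimension by Hu and Wu \cite{HW}.

This paper deals with the next Kodaira dimension, where the known results are mostly counterexamples \cite{To13}, \cite{BO}, \cite{OS}. Colliot-Th\'el\`ene and Voisin \cite[\S7]{CTV} relate $Z(X)$ to the index of the generic fibre for certain families of surfaces without holomorphic $2$-forms. We extend the Calabi-Yau case of Theorem \ref{known} to threefolds whose canonical bundle comes from a curve. We then bound $Z(X)$, with the best possible constant, for every threefold of Kodaira dimension one.

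By a {\it fibration} we mean a morphism $f:X\to B$ with connected fibres onto a smooth projective curve, whose general fibre $F$ has Kodaira dimension $0$. Any threefold of Kodaira dimension one has a birational model with such a fibration. We attach two integers to $f$.
\begin{itemize}
\item The {\it index} $d$ is the gcd of the degrees over $B$ of the curves in $X$. Thus $d=1$ if $f$ has a section. If $F$ is birational to a K3 surface, $d$ divides $c_2=24$.
\item We put $e=p$ if $\lambda:=f_*\omega_{X/B}$ is a nontrivial torsion line bundle whose order is a power of a prime $p\leq19$. In all other cases we put $e=1$. In particular $e=1$ if $B=\PP^1$ or if $\deg\lambda>0$.
\end{itemize}
Both are birational invariants of $f$. Our main result is the following.

\begin{theo}\label{main}
Let $f:X\to B$ be a fibration. Assume that $X$ is birational over $B$ to a projective threefold $Y$ with terminal singularities, such that $K_Y$ is the pull-back of a line bundle on $B$.

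i) If $d=1$, then $e\,Z(X)=0$. In particular, the integral Hodge conjecture holds for $X$ if $d=e=1$.

ii) If the fibres are K3 surfaces and $e=1$, an integral Hodge class of degree $4$ is algebraic if and only if its degree over $B$ is a multiple of $d$. Hence $Z(X)$ is cyclic of order dividing $24$.
\end{theo}

\begin{rema}\label{multiple}{\rm The assumption on $Y$ holds if $p_g(F)=1$ and a minimal model $Y$ of $X$ over $B$ has no multiple fibre, for instance if $p_g(F)=1$ and $f$ has reduced fibres. Indeed, $K_Y$ is then represented by a vertical divisor which is nef over $B$. By Zariski's lemma this divisor is a rational combination of fibres, and the coefficients are integers because no fibre is multiple.}
\end{rema}

\begin{coro}
Let $X$ be a smooth projective threefold with $K_X$ nef and
$$\kappa(X)\leq1,\quad H^0(X,K_X)\neq0,\quad H^1(X,\OO_X)=0.$$
If $\kappa(X)=1$, assume that the Iitaka fibration has a section. Then $X$ satisfies the integral Hodge conjecture.
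\end{coro}

The case $\kappa(X)=0$ is Voisin's theorem. If $\kappa(X)=1$, the Iitaka fibration is a morphism by abundance. Its base is $\PP^1$ and it has no multiple fibre, so Remark \ref{multiple} and Theorem \ref{main} apply.
\cqfd

With no assumption at all on the fibration, we prove:

\begin{theo}\label{bound}
For every fibration $f:X\to B$, and in particular for every threefold of Kodaira dimension one, we have
$$420\,d\,e\,Z(X)=0.$$
One can replace $420$ by $12$ if $F$ is birational to an abelian or bielliptic surface, and by $2$ if it is birational to an Enriques surface.
\end{theo}

For example, any threefold carrying a rational pencil of K3 surfaces satisfies the integral Hodge conjecture at all primes $\geq11$. By \cite[Theorem 1.2]{HW}, the bounds of Theorems \ref{main} and \ref{bound} also hold for $1$-cycles on any smooth projective variety with a rationally connected fibration over $X$.

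None of the three factors in Theorem \ref{bound} can be improved, and nothing similar holds in Kodaira dimension two.

\begin{theo}\label{sharp}
i) For each $k\in\{3,4,5,7\}$, there is a threefold of Kodaira dimension one with $d=e=1$ such that $Z(X)$ has an element of order $k$. Thus $420$ is the smallest possible constant.

ii) For each prime $p\leq19$, there is a threefold of Kodaira dimension one as in Theorem \ref{main}, with $d=1$, $e=p$ and $Z(X)\neq0$.

iii) For each $n\geq2$, there is a threefold of Kodaira dimension one with $d=n$ and $e=1$ such that $Z(X)$ has an element of order $n$.

iv) For each $n\geq2$, there is a product $X$ of a surface of general type and an elliptic curve such that $Z(X)$ has an element of order $n$.
\end{theo}

Parts ii), iii) and iv) are variations on the example of Benoist and Ottem \cite{BO}; see also \cite{CT}. We do not claim that $420\,d\,e$ is optimal for each given pair $(d,e)$.

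Theorem \ref{known} is proved with Noether-Lefschetz loci of very ample surfaces of high degree. When $\kappa(X)=1$, these loci have negative expected dimension. In section \ref{sec1} we apply Voisin's argument to the fibres of $f$ instead. This accounts only for classes carried by a smooth fibre, and the main difficulty lies in the singular fibres. In section \ref{sec2} we show that they contribute nothing more under the assumption of Theorem \ref{main}. The starting point there is a theorem of Esnault and Wittenberg \cite{EW} on semistable K3 surfaces. In section \ref{sec3} we treat arbitrary fibres, using the minimal model program and a fixed point count of the kind used by Nikulin \cite{Ni} and Mukai \cite{Mu}. Section \ref{sec4} contains the examples.

\section{Classes carried by a smooth fibre}\label{sec1}

Homology has integer coefficients unless otherwise stated. After a birational modification, we assume that the generic fibre $X_\eta$ is a minimal surface and that all fibres have simple normal crossing support. Then $F$ is a K3, abelian, Enriques or bielliptic surface.

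For a projective scheme $M$, let
$$Q(M)=H_2(M)/\langle\mbox{classes of curves}\rangle.$$
Since rational Hodge classes on $X$ are algebraic, $Z(X)$ is the torsion subgroup of $Q(X)$. We consider the subgroups
$$V\subset W\subset Q(X),$$
where $V$ is the image of $H_2(F)$, and $W$ is the sum of the images of all the $H_2(X_b)$, $b\in B$. The group $V$ does not depend on the choice of the smooth fibre $F$.

Let $b\in B$, let $t\in\C(B)$ be a local parameter at $b$, and let $\Delta$ be a small disc around $b$. As $X_\Delta=f^{-1}(\Delta)$ retracts onto $X_b$, we can define
$$A_b={\rm Coker}\,(H_2(F)\to Q(X_b)),$$
where $F$ is a nearby fibre. Then $W/V$ is a quotient of $\bigoplus_bA_b$.

The purpose of this section is to prove:

\begin{prop}\label{vertical}
The torsion subgroup of $V$ is killed by $e$.
\end{prop}

We need two lemmas. The first assertion of Lemma \ref{logform} is contained in the proof of \cite[Lemma 3.1]{To}.

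\begin{lemm}\label{free}
If $M$ is projective of pure dimension $2$, then $Q(M)$ is torsion free.
\end{lemm}
{\bf Proof.} We may assume $M$ reduced. Let $\alpha\in H_2(M)$ have an algebraic multiple. Choose a curve $C\subset M$ which supports this multiple and contains the singular locus. We have the exact sequence
$$H_2(C)\to H_2(M)\to H^2(M\setminus C,\Z).$$
The image of $\alpha$ on the right is torsion. It is thus the Chern class of the line bundle attached to a finite cyclic \'etale cover. This line bundle is algebraic, so it becomes trivial when $C$ is enlarged. Then $\alpha$ comes from $H_2(C)$.
\cqfd

\begin{lemm}\label{logform}
Let $D=(X_b)_{red}$ and assume $Q(X_b)\neq0$. Then $H^2(D,\OO_D)\neq0$. Moreover, over a Zariski neighbourhood of $b$ there is a section $\Omega$ of $\omega_X(D)$ which is not a section of $\omega_X$. In particular $p_g(F)=1$.
\end{lemm}
{\bf Proof.} The space $H^2(D,\OO_D)$ is the piece ${\rm Gr}^0$ of the Hodge filtration on $H^2(D,\C)$. If it vanishes, $H^2(D,\Q)$ is pure of type $(1,1)$. Every class in $H_2(D,\Q)$ then comes from a Hodge class on the normalization of $D$, and so is algebraic. Lemma \ref{free} gives $Q(D)=0$, a contradiction.

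By duality, $H^0(D,\omega_D)\neq0$. Consider the sequence
$$0\to\omega_X\to\omega_X(D)\to\omega_D\to0.$$
Since $R^1f_*\omega_X$ is torsion free \cite{Ko}, the sections of $\omega_D$ lift to $f_*\omega_X(D)$.
\cqfd

{\bf Proof of Proposition \ref{vertical}.} If $Q(X_b)=0$ for some $b$, then $V=0$. We thus assume that Lemma \ref{logform} applies at every point. Let $U\subset B$ be a dense open set over which $f$ is smooth. There are two cases.

\smallskip
a) {\it The line $H^{2,0}$ is not flat in $R^2f_*\C$.} We use Green's density argument, as in \cite[Proposition 1]{Vo}. On a disc in $U$, let $\omega_t\in H^2(F,\C)$ be a holomorphic generator of $H^{2,0}(X_t)$. We choose the centre so that the derivative $\omega'_0$ has a nonzero $(1,1)$-part. There is then a real $(1,1)$-class $\gamma_0$ with $\gamma_0\cdot\omega'_0\neq0$, and the function $t\mapsto\gamma_0\cdot\omega_t$ has a simple zero at $0$.

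By Rouch\'e's theorem, $t\mapsto\gamma\cdot\omega_t$ has a zero for all $\gamma$ in an open cone of $H^2(F,\R)$ around $\gamma_0$. Each integral class in this cone is therefore algebraic on some fibre. The integral points of an open cone generate the lattice, so $V=0$.

\smallskip
b) {\it The line $H^{2,0}$ is flat.} The monodromy then preserves a polarized Hodge structure, so it is finite. Let $\chi$ be its character on $H^{2,0}$, and let $m$ be the order of $\chi$.

We claim that $\lambda$ has order $m$. Near any $b\in B$, let $\omega_t$ be a flat multivalued generator of $H^{2,0}$, and write
$$\Omega=h(t)\,\frac{dt}{t}\wedge\omega_t,\qquad h(t)=\sum_{j\in a+\Z}c_jt^j,$$
with $a\in\Q$. The $L^2$ norm of $\omega_t$ on $X_t$ is constant. The form $|t|^\epsilon\Omega$ is square integrable near $X_b$ for all $\epsilon>0$, but not for $\epsilon=0$. It follows that the smallest exponent occurring in $h$ is $0$. Thus $h$ and $\omega_t$ are single valued. Furthermore, a holomorphic form $u(t)\,dt\wedge\omega_t$ extends across $X_b$ if and only if it is square integrable, that is, if and only if $u$ extends across $0$. So $\omega_t$ is a local frame of $\lambda$. Hence $\chi$ is a unitary character of $\pi_1(B)$ and $\lambda$ is the associated line bundle, which proves the claim.

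As $p_g(F)=1$, the Hodge structure $Q(F)\otimes\Q$ is simple. It has rank at most $21$. Let $g$ be a monodromy operator such that $\chi(g)$ has order $m$. The cyclotomic polynomial $\Phi_m$ then satisfies $\Phi_m(g)=0$ on $Q(F)$, and in particular $\varphi(m)\leq21$. The surjection $Q(F)\to V$ is invariant under $g$, so $\Phi_m(1)V=0$. If $m>1$, we have $\Phi_m(1)=e$, and we are done.

If $m=1$, the transcendental part of $H^2(F,\Q)$ is monodromy invariant. By Deligne's global invariant cycle theorem, it is the image of the transcendental part of $H^2(X,\Q)$. The latter is orthogonal to all curves in $X$. Thus $Q(F)\to Q(X)$ is injective, and $V$ is torsion free.
\cqfd

\section{Proof of Theorem \ref{main}}\label{sec2}

In this section, until the final proof, we assume that $X_\eta$ is a K3 surface or an abelian surface with a rational point.

\medskip
{\bf The singular fibres.} Fix $b\in B$. We work over a Zariski neighbourhood of $b$, shrunk whenever necessary, on which $f$ is smooth outside $b$. A {\it model} is a normal variety, projective over this neighbourhood and isomorphic to $X$ outside the fibre over $b$.

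\begin{lemm}\label{resol}
a) Let $\rho:M'\to M$ be a projective resolution of a klt analytic space. Then $H_2(M')\to H_2(M)$ is surjective, and its kernel is spanned over $\Q$ by contracted curves.

b) If $\rho:X\to Y$ is a resolution of a klt model, isomorphic outside $Y_b$, then $Q(X_b)\cong Q(Y_b)$. Hence $A_b$ can be computed on any klt model.
\end{lemm}
{\bf Proof.} a) (Compare \cite[12.1.3]{KM92}.) The fibres of $\rho$ are simply connected \cite{Ta}. The Leray spectral sequence thus gives, for any group of coefficients $\Lambda$, an exact sequence
$$0\to H^2(M,\Lambda)\to H^2(M',\Lambda)\to H^0(M,R^2\rho_*\Lambda).$$
Taking $\Lambda=\Q/\Z$ proves surjectivity. Next let $u\in H^2(M',\Q)$ vanish on all contracted curves. As $R^2\rho_*\OO_{M'}=0$, near any fibre of $\rho$ a multiple of $u$ is the class of a line bundle. This bundle is numerically trivial on the fibre, so $u$ restricts to zero there. Thus $u$ comes from $M$, and the second assertion follows by duality.

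b) Apply a) to $X_\Delta\to Y_\Delta$. Every curve in $Y_b$ has a multiple which lifts to $X_b$. Therefore $Q(X_b)\to Q(Y_b)$ is surjective with torsion kernel, and Lemma \ref{free} concludes.
\cqfd

We write $A_b(n)$ for the group $A_b$ of the family obtained by the base change $t=s^n$. A proper map of degree $n$ between complex manifolds has a cokernel on $H_2$ which is killed by $n$. It follows that
\begin{equation}\label{transfer}
A_b(n)=0\ \Longrightarrow\ nA_b=0.
\end{equation}

\begin{lemm}\label{semistable}
We have $A_b=0$ in each of the following cases:

a) $X_\eta$ is a K3 surface and $X_b$ is reduced with simple normal crossings;

b) $X_\eta$ is an abelian variety and the local monodromy on $H^1(F)$ is unipotent.

In particular, there is always an $n$ such that $A_b(n)=0$.
\end{lemm}
{\bf Proof.} a) Let $D_i$, $i\in I$, be the components of $X_b$. Intersection with the $D_i$ gives an exact sequence
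$$H_2(X_\Delta\setminus X_b)\to H_2(X_\Delta)\to\Z^I.$$
As $H_1(F)=0$, the first group is a quotient of $H_2(F)$. So $A_b$ embeds in the group
$$P=\Big\{(a_i)\in\Z^I:\ \sum a_i=0\Big\}\Big/\big\langle(C\cdot D_i)_i:\ C\subset X_b\mbox{ a curve}\big\rangle.$$
Taking the closure of a $0$-cycle in the model over $\C[[t]]$, and intersecting it with the $D_i$, defines a homomorphism
$$CH_0(X_{\C((t))})_{\deg 0}\to P.$$
It is surjective, because a formal section passes through a general point of each $D_i$. By \cite[Theorem 5.1]{EW}, the degree zero part of $CH_0$ of a semistable K3 surface over $\C((t))$ is divisible. Since $P$ is finitely generated, $P=0$.

b) The abelian variety has semi-abelian reduction, with toric rank $r\leq2$ and abelian part $E$ of dimension $2-r$. We use the regular projective model given by Mumford's construction \cite[\S\S3--4]{Ku}. Its reduced special fibre $D$ is the quotient, by a free action of $\Z^r$, of a fibre bundle over $E$. The fibre $\Pi$ of this bundle is a locally finite union of smooth projective toric varieties. Their nonempty intersections are again such varieties, and the nerve is a triangulation of $\R^r$.

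It follows that $\Pi$ is simply connected, and by Mayer-Vietoris $H_2(\Pi)$ is generated by curves. Thus $\pi_2(D)=H_2(\Pi)$ maps to algebraic classes in $H_2(D)$. The group $\pi=\pi_1(D)$ is an extension of $\Z^r$ by $\pi_1(E)$, so it is torsion free. Because of the zero section, it is a quotient of $\pi_1(F)$. Hence $\pi$ is free abelian, and $H_2(F)\to H_2(\pi)=\bigwedge^2\pi$ is surjective. Hopf's exact sequence
$$\pi_2(D)\to H_2(D)\to H_2(\pi)\to0$$
now gives $A_b=0$.

The last assertion follows from semistable reduction.
\cqfd

The next statement removes the factor $n$ in (\ref{transfer}).

\begin{prop}\label{lc}
If there is a model $Y$ such that $(Y,Y_b)$ is log canonical, then $A_b=0$.
\end{prop}
{\bf Proof.} Choose $n$ with $A_b(n)=0$, and let $Y'$ be the pull-back of $Y$ by $t=s^n$. Since $Y_b$ is reduced, $Y'$ is normal. It has the same special fibre as $Y$, and $K_{Y'}+Y'_b$ is the pull-back of $K_Y+Y_b$. So $(Y',Y'_b)$ is log canonical \cite[5.20]{KM}. The special fibres are Cartier divisors containing all the singular points, hence $Y$ and $Y'$ are klt.

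By Lemma \ref{resol}, $A_b$ and $A_b(n)$ can be computed on $Y$ and $Y'$. But $Y'\to Y$ identifies the special fibres, the nearby fibres and the specialization maps. Thus $A_b\cong A_b(n)=0$.
\cqfd

{\bf The horizontal classes.} Let $U\subset B$ be an affine open set over which $f$ is smooth. A class in $H^4(X,\Z)$ which vanishes on $X_U$ has its image in $W$. Let $\mathcal H=R^3f_*\Z$ be the local system on $U$ with fibre $H_1(F)$. The Leray spectral sequence gives an exact sequence
\begin{equation}\label{leray}
0\to H^1(U,\mathcal H)\to H^4(X_U,\Z)\stackrel{\deg}{\longrightarrow}\Z.
\end{equation}

Let $J\to U$ be an abelian scheme, and let $\mathcal H_J$ be the local system of first homology groups of its fibres. The exponential sequence attaches to a holomorphic section $\sigma$ a class $\delta(\sigma)\in H^1(U,\mathcal H_J)$. Suppose that $J$ is the relative Albanese scheme of $X_U$, and that $z$ is a $1$-cycle of degree $0$ over $B$. Then the image of $[z]$ in $H^1(U,\mathcal H_J)$ is $\delta({\rm alb}\,z)$, where ${\rm alb}\,z$ is the algebraic section defined by $z$ (see \cite[8.2.2]{Vobook}).

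\begin{lemm}\label{saturated}
The classes $\delta(\sigma)$, for $\sigma$ an algebraic section of $J$, form a saturated subgroup of $H^1(U,\mathcal H_J)$.
\end{lemm}
{\bf Proof.} Assume $n\beta=\delta(\sigma)$ with $\sigma$ algebraic. As $U$ is Stein, $\beta=\delta(\sigma')$ for a holomorphic section $\sigma'$. Then $n\sigma'-\sigma=\exp v$ for a section $v$ of the Lie algebra bundle. The section $\sigma''=\sigma'-\exp(v/n)$ satisfies $\delta(\sigma'')=\beta$ and $n\sigma''=\sigma$. It is a section of the finite \'etale cover $[n]^{-1}(\sigma)\to U$, so it is algebraic.
\cqfd

\begin{prop}\label{horizontal}
a) If $X_\eta$ is a K3 surface, every class whose degree over $B$ is a multiple of $d$ has its image in $W$.

b) If $X_\eta$ is an abelian variety, then $Z(X)\subset W$.
\end{prop}
{\bf Proof.} Subtracting an algebraic class, we may assume in both cases that our class $\alpha$ has degree $0$. In case a) we have $\mathcal H=0$, and (\ref{leray}) concludes.

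In case b), take $J=X_U$. A multiple of $\alpha$ is algebraic, so by Lemma \ref{saturated} we have $\alpha_{|X_U}=\delta(\sigma)$ for an algebraic section $\sigma$. Then $\alpha-[\sigma]+[0]$ vanishes on $X_U$.
\cqfd

{\bf Proof of Theorem \ref{main}.} The generic fibre of $Y$ is smooth with trivial canonical bundle. So it is a K3 surface or a torsor under an abelian surface. The class of the torsor is killed by $d$, hence it is trivial if $d=1$. The results of this section therefore apply in both cases i) and ii).

We may assume that $X$ is a log resolution of $Y$ and of its fibres. Let us show that $A_b=0$ for all $b$. This is clear if $Q(X_b)=0$. Otherwise, let $\Omega$ be the form of Lemma \ref{logform}, and let $\Omega_0$ generate $K_Y$ over a neighbourhood of $b$. As $Y$ is terminal, $\Omega_0$ generates $f_*\omega_X$ at $b$. Now $t\Omega$ is holomorphic on $X$ while $\Omega$ is not, so $\Omega$ is a unit times $\Omega_0/t$. Thus the generator $\Omega_0/t$ of $K_Y+Y_b$ has logarithmic poles on $X$. This says that $(Y,Y_b)$ is log canonical, and $A_b=0$ by Proposition \ref{lc}.

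We conclude that $W=V$. By Proposition \ref{horizontal}, the Hodge classes of degree divisible by $d$ have their image in the torsion subgroup of $V$. This subgroup is killed by $e$, by Proposition \ref{vertical}.
\cqfd

\section{The case of an arbitrary fibration}\label{sec3}

The groups $A_b$ need not vanish in general. We bound them as follows.

\begin{prop}\label{localab}
If $X_\eta$ is an abelian variety, then $12A_b=0$.
\end{prop}

\begin{prop}\label{localK3}
If $X_\eta$ is a K3 surface, then $A_b$ is killed by a positive integer $\leq7$.
\end{prop}

{\bf Proof of Theorem \ref{bound}.} We assume these two propositions. Let $c$ be the constant $420$, $12$ or $2$ of the statement. By Proposition \ref{vertical}, it suffices to prove that $c\,d\,Z(X)\subset V$.

\smallskip
{\it K3 fibres.} We have $d\,Z(X)\subset W$ by Proposition \ref{horizontal}. Since $420$ is the lcm of $1,\ldots,7$, Proposition \ref{localK3} gives $420\,W\subset V$.

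\smallskip
{\it Abelian fibres.} Let $B'\to B$ be the normalization of a multisection of degree $n$. Let $X'\to B'$ be a smooth model of the pulled-back family, with its map $\pi:X'\to X$. The fibration $X'\to B'$ has a section. By Propositions \ref{horizontal} and \ref{localab}, $12\,Z(X')$ lies in the image of $H_2(F)$. As $\pi_*\pi^*=n$, we get $12\,n\,Z(X)\subset V$. The gcd of these integers $n$ is $d$.

\smallskip
In the two remaining cases $p_g(F)=0$, so $W=0$ by Lemma \ref{logform}. It is then enough to show, for a Hodge class $\alpha$ of degree $0$ over $B$, that $c\,\alpha$ agrees with an algebraic class on some $X_U$.

\smallskip
{\it Enriques fibres.} Here $\mathcal H=\Z/2$, so $2\alpha$ vanishes on $X_U$ by (\ref{leray}).

\smallskip
{\it Bielliptic fibres.} The elliptic fibration of the geometric generic fibre over a curve of genus $0$ is unique. So it is defined over $\C(B)$, and its base is $\PP^1$ by Tsen's theorem. Let $C\subset X_\eta$ be a smooth fibre over a rational point. After shrinking $U$, the Jacobian of $C$ extends to an abelian scheme $J\to U$, isogenous to the Albanese scheme of $X_U$.

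The map $\mathcal H_J\to\mathcal H$ is injective. The fibre of its cokernel is the first homology group of an orbifold $\PP^1$ whose multiplicities lie in $\{2,3,4,6\}$, so it is killed by $12$. Multiplication by $12$ on $\mathcal H$ thus factors through a map $\psi:\mathcal H\to\mathcal H_J$. A multiple of $\psi$ is induced by an isogeny from the Albanese scheme to $J$.

Since a multiple of $\alpha$ is algebraic, Lemma \ref{saturated} gives $\psi(\alpha_{|X_U})=\delta(\sigma)$ for an algebraic section $\sigma$ of $J$. The Brauer group of $\C(B)$ is trivial, so $\sigma$ is the class of a divisor of degree $0$ on $C$. The closure $z$ of this divisor in $X$ satisfies $[z]=12\alpha$ on $X_U$.
\cqfd

{\bf Proof of Proposition \ref{localab}.} We may assume $Q(X_b)\neq0$, so that $H^2(D,\OO_D)\neq0$ for $D=(X_b)_{red}$. Let $g$ be the semisimple part of the local monodromy. It acts on the limit mixed Hodge structures $H^i_{lim}$. By \cite[\S2]{St}, $H^2(D,\OO_D)$ is the $g$-invariant part of the line
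$${\rm Gr}^0H^2_{lim}={\textstyle\bigwedge^2}\,{\rm Gr}^0H^1_{lim},$$
the grading being that of the Hodge filtration. Hence the eigenvalues of $g$ on ${\rm Gr}^0H^1_{lim}$ are of the form $\zeta,\zeta^{-1}$. The polarization shows that its eigenvalues on ${\rm Gr}^1H^1_{lim}$ are the same. The trace $2(\zeta+\zeta^{-1})$ is rational, so $\zeta^{12}=1$. Thus $A_b(12)=0$ by Lemma \ref{semistable}, and we conclude by (\ref{transfer}).
\cqfd

For K3 surfaces we shall use the following lemma, proved in the appendix.

\begin{lemm}\label{quotient}
Let $M$ be a connected reduced projective surface with $H_1(M)=0$. Let a finite cyclic group $G$ act on $M$, freely outside finitely many smooth points. For each branch point $x\in M/G$, let $G_x$ be the corresponding stabilizer, and put
$$R={\rm Ker}\,\Big(\bigoplus_xG_x\to G\Big).$$
There is a topologically defined exact sequence
$$H_2(M)\to H_2(M/G)\stackrel{\partial}{\to}R\to0.$$
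If $G_x=G$, there is a curve $\Gamma\subset M/G$ such that the $x$-component of $\partial[\Gamma]$ generates $G$.
\end{lemm}

{\bf Proof of Proposition \ref{localK3}.} We may assume $Q(X_b)\neq0$. Let $D$ and $\Omega$ be as in Lemma \ref{logform}. Over a small enough neighbourhood of $b$, the divisor $E={\rm div}\,\Omega+D$ is effective, is supported on $D$, and misses at least one component of $D$.

\smallskip
{\it Step 1. A minimal model.} Run the minimal model program for $K_X+D\sim E$ over the base \cite{flips}. It changes only the special fibre, and it can contract only components of $E$. We obtain a $\Q$-factorial dlt pair $(Y,D_Y)$, with $D_Y=(Y_b)_{red}$. The transform of $E$ is nef, effective, and misses a component of the fibre, so it is zero by Zariski's lemma. Thus $\Omega$ trivializes $K_Y+D_Y$. We write
$$Y_b=\sum_Sm_SS,\qquad k=\gcd(m_S).$$

\smallskip
{\it Step 2. We have $kA_b=0$ and $A_b(k)=0$.} Fix a component $S$ and a small rational $\epsilon>0$. Run the program again, for
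$$K_Y+D_Y-\epsilon S\sim_\Q\frac{\epsilon}{m_S}(Y_b-m_SS).$$
By the same argument it contracts all components of the fibre except $S$. The resulting model $Y^S$ has special fibre $m_SS$. The pair $(Y^S,S)$ is log canonical, because $K_{Y^S}+S$ is trivialized by the logarithmic form $\Omega$.

The normalized base change of $Y^S$ by $t=s^{m_S}$ is \'etale in codimension one over $Y^S$, and its special fibre is reduced. By \cite[5.20]{KM}, it satisfies the assumption of Proposition \ref{lc}. So $A_b(m_S)=0$. By (\ref{transfer}), $m_S$ kills $A_b$ and $m_S/k$ kills $A_b(k)$. This holds for every $S$, which proves both claims.

\smallskip
{\it Step 3. The cover of degree $k$.} Assume from now on that $k>1$. Let $Y'$ be the normalized base change of $Y$ by $t=s^k$, and let $D'$ be its reduced special fibre. The map $Y'\to Y$ is Galois with group $G=\mu_k$, and it is \'etale in codimension one. Thus $Y'$ is klt, $(Y',D')$ is log canonical, and $K_{Y'}+D'$ is trivialized by the $G$-invariant form $\Omega$.

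We use the following fact about the different \cite[16.6]{flips}: a plt surface pair $(\Sigma,C)$, with $C$ reduced and $K_\Sigma+C$ Cartier, has $\Sigma$ smooth along $C$. Applied to hyperplane sections of $Y$, it shows that $Y$ is smooth at the generic point of every curve in $D_Y$; for double curves this is part of the dlt condition. By adjunction, each component $S$, with its double curves as boundary, is then a dlt pair with trivial log canonical class. The same fact shows that $S$ is smooth along these curves.

The pair $(Y,S)$ is plt, so the inverse image $S'$ of $S$ is normal and klt \cite[5.20, 5.50, 5.51]{KM}. By purity of the branch locus, $Y'\to Y$ is \'etale over the smooth locus of $Y$. So $S'\to S$ is \'etale in codimension one, hence over the whole smooth locus of $S$. It follows that $G$ acts freely on $D'$ outside a finite set. At the points of this set $D'$ is klt with trivial canonical class, that is, smooth or Du Val.

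The surface $D'$ is connected and simply connected. Indeed, the part of $Y'$ over the punctured disc has fundamental group $\Z$, and this group surjects onto $\pi_1(D')$. Small loops around the components of $D'$ show that the kernel contains all the integers $m_S/k$, whose gcd is $1$.

Being a union of log canonical centres, $D'$ is Du Bois \cite{KK}. So $H^1(D',\C)$ surjects onto $H^1(D',\OO_{D'})$, and the latter vanishes. Moreover $D'$ is Cohen-Macaulay \cite[5.25]{KM}, and the residue of $\Omega$ is an invariant trivialization of $\omega_{D'}$. Hence $H^0(D',\OO_{D'})$ and $H^2(D',\OO_{D'})$ are both the trivial one-dimensional representation of $G$.

\smallskip
{\it Step 4. We have $k\leq8$.} Let $M\to D'$ be the minimal resolution of the Du Val points found above. It changes neither $H_1$ nor the cohomology of $\OO$. Every point of $M$ with nontrivial stabilizer is a smooth point, near which there is an invariant symplectic form. So these points are isolated. At a fixed point $x$ of a generator $g$ of $G$, the eigenvalues of $g$ are $\zeta_x,\zeta_x^{-1}$, with $\zeta_x$ a primitive $k$-th root of unity. The Lefschetz formula \cite{BFQ} reads
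\begin{equation}\label{lefschetz}
2=\sum_{g(x)=x}\frac{1}{|1-\zeta_x|^2}.
\end{equation}
In particular there is a fixed point $x$. We can choose the generator so that $\zeta_x=\exp(2\pi i/k)$. All terms being positive, we get $4\sin^2(\pi/k)\geq1/2$, which means $k\leq8$. If $k\leq7$, Step 2 finishes the proof.

\smallskip
{\it Step 5. If $k=8$, then $4A_b=0$.} Each term of (\ref{lefschetz}) equals $1\pm\sqrt2/2$, so $G$ has exactly two fixed points $x_1,x_2$. All other stabilizers are killed by $4$.

Since $A_b(8)=0$, Lemma \ref{resol} shows that $A_b$ is the cokernel of $Q(D')\to Q(D_Y)$. The map $M/G\to D_Y$ contracts trees of rational curves, so it is surjective on $H_2$. By Lemma \ref{quotient}, $A_b$ is therefore a quotient of $R/\langle\partial[\Gamma]\rangle$, where the $x_1$-component of $\partial[\Gamma]$ generates $G$.

Any element of this group has a representative in $R$ whose $x_1$-component is zero. Its $x_2$-component is then minus the sum of the remaining ones. Hence it is killed by $4$.
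\cqfd

\section{Proof of Theorem \ref{sharp}}\label{sec4}

We use specialization of cycles, as in \cite{trento} and \cite{BO}. Let $\mathcal Y\to\Delta$ be a projective morphism to a disc. The relative Chow space has countably many components, each proper over $\Delta$. So for very general $t$, every curve in $Y_t$ is homologous in $\mathcal Y$ to a $1$-cycle of $Y_0$.

For part i) we need the following lemma, also proved in the appendix.

\begin{lemm}\label{existence}
For $k\in\{3,4,5,7\}$, there is a projective K3 surface $F$ with a faithful symplectic action of $G=\mu_k$, such that the group
$$N={\rm Coker}\,(H_2(F)\to Q(F/G))$$
has an element of order $k$.
\end{lemm}

{\bf Proof of i).} Take $F$ and $G$ as in the lemma. Let $C_t$ be the smooth projective curve with equation
\begin{equation}\label{curve}
y^k=\frac{(x-t)(x-1)(x-2)}{(x+t)(x+1)(x+2)},
\end{equation}
for small $t\neq0$. It is a $G$-cover of $\PP^1$, totally ramified at six points, and its genus is at least $2$. The quotient $Y_t=(F\times C_t)/G$ has isolated singularities of type $\frac1r(1,-1,a)$ with $a$ prime to $r$, and these are terminal. A resolution $X$ of $Y_t$ thus has Kodaira dimension one. Its Iitaka fibration has base $\PP^1$, and a fixed point of $G$ on $F$ gives a section. So $d=e=1$.

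Let $\gamma\in H_2(F/G)$ have order $k$ in $N$. Let $i,j:F/G\to Y_t$ be the inclusions of the reduced fibres over $x=t$ and $x=1$, and put
$$\alpha=i_*\gamma-j_*\gamma\in H_2(Y_t).$$
A multiple of $\gamma$ comes from $H_2(F)$, and the two induced maps $F\to Y_t$ are homotopic. Hence $\alpha$ is a torsion class.

Blow up the point $(0,0)$ of $\PP^1\times\Delta$. On the resulting surface, the divisor of the right hand side of (\ref{curve}) consists of six disjoint sections. So the curves $C_t$ fit into a family $\mathcal C$ of $G$-curves, with $C_0=C'\cup C''$. The component $C'$ contains the limits of the points $x=\pm t$, the component $C''$ contains the other four ramification points, and $C'\cap C''$ is one free orbit. The central fibre of $\mathcal Y=(F\times\mathcal C)/G$ is accordingly $Y'\cup Y''$, with $Y'\cap Y''=F$. Since $H_1(F)=0$, we have
$$H_2(\mathcal Y)=H_2(Y_0)=\big(H_2(Y')\oplus H_2(Y'')\big)/H_2(F).$$

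Define $\theta:H_2(\mathcal Y)\to N$ to be zero on $H_2(Y'')$, and to be induced by the projection $Y'\to F/G$ on $H_2(Y')$. This map vanishes on all curves of $Y_0$, hence on all curves of a very general $Y_t$. On the other hand, $\theta(\alpha)$ is the class of $\gamma$. So the order of $\alpha$ in $Q(Y_t)$ is a multiple of $k$.

By Lemma \ref{resol} a), $\alpha$ lifts to a class on $X$ which has an algebraic multiple. The order of this lift in $Z(X)$ is a multiple of $k$.
\cqfd

{\bf Proof of ii), iii) and iv).} Let $\mathcal B\to\Delta$ be a family of curves of genus $\geq1$, whose only singular fibre $B_0$ is irreducible with one node. There is a continuous map $\phi:\mathcal B\to S^1$ which is surjective on $\pi_1(B_t)$ and null-homotopic on the normalization $\widetilde B_0$.

Let $S$ be a smooth projective surface with an automorphism $g$ of finite order. Let $\mathcal C\to\mathcal B$ be the \'etale cover with group $\langle g\rangle$ pulled back by $\phi$ from the connected cover of $S^1$. Put $\mathcal X=(S\times\mathcal C)/\langle g\rangle$. It maps to the mapping torus $T$ of $g$. The normalization of $X_0$ is $S\times\widetilde B_0$, and its map to $T$ is homotopic to the projection onto $S\subset T$. Therefore, for very general $t$, we obtain a homomorphism
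\begin{equation}\label{torus}
Q(X_t)\to H_2(T)/NS(S).
\end{equation}

For ii), take $B_t$ of genus $2$. Take for $S$ a K3 surface and for $g$ a non-symplectic automorphism of order $p$ with a fixed point; these exist for all primes $p\leq19$ \cite{AST}. Then $X_t\to B_t$ is smooth and has a section. Its canonical bundle comes from $B_t$, and $\lambda$ has order $p$. The target of (\ref{torus}) is $Q(S)/(g-1)Q(S)$. This group is finite and nonzero, because $Q(S)$ is a nonzero lattice over $\Z[\zeta_p]$. It surjects onto $V$, and (\ref{torus}) provides a left inverse. Thus $0\neq V\subset Z(X_t)$.

Now take $g={\rm id}$ and $B_t$ of genus $1$. Then (\ref{torus}) induces a map $Q(S\times B_t)\to H_1(S)$. If $\ell$ is a loop on which $\phi$ has degree $1$, this map sends $\tau\times\ell$ to $\tau$. So $Z(S\times B_t)$ has an element of order $n$ as soon as $H_1(S)$ has one. A Godeaux-Serre surface of general type with fundamental group $\Z/n$ gives iv).

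For iii), let $C$ be the curve (\ref{curve}) with $k=n$. Let $\mu_n$ act faithfully by translations on an elliptic curve $E$, and take $S=(E\times C)/\mu_n$. The elliptic fibration $S\to\PP^1$ has six fibres of multiplicity $n$ and a multisection of degree $n$. Hence $S\times B_t$ has Kodaira dimension one, with $d=n$ and $e=1$. The group $H_1(S)$ has rank $2$, and it surjects onto the first homology group $(\Z/n)^5$ of the base orbifold. So it has an element of order $n$.
\cqfd

\section{Appendix}

{\bf Proof of Lemma \ref{quotient}.} Let $\Sigma\subset M$ be the finite set of points with nontrivial stabilizer. In equivariant homology we have the exact sequence
$$H_2^G(M)\to H_2^G(M,\Sigma)\to H_1^G(\Sigma)\to H_1^G(M).$$
The second group is $H_2(M/G,\Sigma/G)=H_2(M/G)$, and the third is $\bigoplus_xG_x$. Since $H_1(M)=0$ and $H_2(G)=0$, the last group is $G$ and the first is a quotient of $H_2(M)$. This gives the exact sequence.

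The $x$-component of $\partial\gamma$ is obtained by intersecting $\gamma$ with the link $S^3/G_x$ of $x$ and taking the class in $H_1(S^3/G_x)=G_x$. Assume $G_x=G$. Near the corresponding point of $M$, choose a regular function which is an eigenvector for $G$, vanishes at the point, and has nonzero differential there. It defines an invariant curve in $M$, smooth at that point. The image $\Gamma$ of this curve meets the link in the quotient of a circle by a free action of $G$. This loop generates $G$.
\cqfd

{\bf Proof of Lemma \ref{existence}.} By \cite{Ni}, K3 surfaces with a symplectic action of $G$ exist, and the singularities of the quotient are those in the table below. The groups $R$ follow.
$$
\begin{array}{c|cccc}
k&3&4&5&7\\ \hline
{\rm Sing}\,(F/G)&6A_2&4A_3+2A_1&4A_4&3A_6\\
R&(\Z/3)^5&(\Z/4)^3\oplus(\Z/2)^2&(\Z/5)^3&(\Z/7)^2
\end{array}
$$
Put $L=H_2(F/G)$, so that $L\otimes\Q=H^2(F,\Q)^G$. Its rank is at least $4$. By duality, $L$ is the second cohomology group of the smooth locus of $F/G$. This locus has fundamental group $G$, so the torsion subgroup $L_{tors}$ is cyclic.

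Choose $\xi\in L$ whose direction is very close to that of an invariant K\"ahler class. By the local Torelli theorem, the deformations of $(F,G)$ are parameterized by an open subset of the period quadric in $\PP(L\otimes\C)$. The hyperplane $\xi^\perp$ meets this subset at points where $\xi$ is a K\"ahler class. We replace $F$ by a very general such deformation. Then $F$ is projective. The quadric in $\xi^\perp$ is nondegenerate of rank $\geq3$, so no open subset of it lies in a hyperplane of $\xi^\perp$. Hence all invariant rational $(1,1)$-classes on $F$ are proportional to $\xi$.

The classes of curves in $F/G$ thus lie in the saturation $L_\xi$ of $\Z\xi$ in $L$, a group with two generators. By Lemma \ref{quotient}, $N$ is a quotient of $R$ which surjects onto $R/\partial L_\xi$. For $k=3,4,5$, the table shows that any quotient of $R$ by two elements has an element of order $k$.

For $k=7$ we choose $\xi$ more carefully. The space $L/(7L+L_{tors})$ has dimension $4$, while $R$ has dimension $2$. So we can take $\xi$ in ${\rm Ker}\,\partial$ but not in $7L+L_{tors}$. These conditions are stable under adding $7L$, hence compatible with the condition on the direction of $\xi$. The index of $\Z\xi+L_{tors}$ in $L_\xi$ is now prime to $7$. Therefore $\partial L_\xi=\partial L_{tors}$ is cyclic, and $R/\partial L_\xi\neq0$.
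\cqfd

\end{document}
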